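\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\gl}{\mathfrak{gl}_2}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{question}[teo]{Question}
\newtheorem*{nota}{Notation}

\title{The moduli spaces of surfaces below the Castelnuovo line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Let $\M_{K^2,\chi}$ be the Gieseker moduli space of complex surfaces of
general type with invariants $K^2$ and $\chi$. A classification of these
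surfaces usually produces a list of strata. The harder step is to decide how
the strata fit together.

For $K^2=6$, $p_g=4$, Horikawa \cite{hor} found eleven strata and four
irreducible components. Bauer, Catanese and Pignatelli \cite{bcp} discovered
a further incidence, which leaves at most two connected components. They
suggested that components might be kept apart by the transitivity, or
intransitivity, of the monodromy of a genus $2$ pencil.

Near the Noether line the problem has been attacked one line at a time.
Horikawa treated $K^2=2\chi-6$, $2\chi-5$, $2\chi-4$ (see also \cite{cp}),
and Mart\'i S\'anchez \cite{ms} described the surfaces with $K^2=2\chi-2$.
Below the Castelnuovo line $K^2=3\chi-10$ much is known about the individual
surfaces: by work of Horikawa, Beauville \cite{be} and Xiao \cite{xh} they
carry hyperelliptic pencils of small genus. There are structure theorems for
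such pencils in \cite{cpi,mu}, and moduli of genus $2$ Albanese fibrations
were studied by Seiler \cite{se}. To our knowledge, however, the components
of the moduli spaces in this sector have not been determined.

We determine them here, for every irregularity and for all but finitely many
points of the sector. Throughout, the invariants satisfy
\begin{equation*}
\chi\geq 42,\qquad 2\chi-6\leq K^2<3\chi-10. \tag{$*$}
\end{equation*}

\begin{nota}
A {\bf numerical type} is a tuple $(g,q,s_3,s_4,s_5,d)$ of nonnegative
integers of one of the following forms:
\begin{itemize}
\item $g=2$, $s_4=s_5=d=0$, and $s_3+6q=K^2-2\chi+6$;
\item $g=3$, $s_5=0$, and $5s_3+2s_4+8d+32q=3K^2-8\chi+32$;
\item $g=4$, $q=d=0$, $2s_3+s_4+3s_5=K^2-3\chi+15$, and $\chi+s_3+s_4$ is odd.
\end{itemize}
To it we attach the integer $b$ given by
$$gb=2\chi+2(g-1)(1-q)+2s_3+2s_4+8s_5+5d .$$
\end{nota}

Here $g$ will be the genus of the pencil and $q$ the genus of its base. The
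number $d$ counts double fibres, and the $s_m$ count the fibres containing
an essential singularity of the branch curve of multiplicity $m$.

\begin{teo}\label{main}
Assume $(*)$.

{\rm (1)} The reduced base of the Kuranishi family of every canonical model
in $\M_{K^2,\chi}$ is smooth. Hence the irreducible components of
$\M_{K^2,\chi}$ are pairwise disjoint.

{\rm (2)} The components are exactly the following.
\begin{itemize}
\item[(T)] One for each numerical type, except that there are two if $g=3$
and $s_4=d=0$.
\item[(I)] In addition, for each numerical type with $d=0$:
\begin{itemize}
\item if $g=2$, one component provided that $4\mid b$;
\item if $g=3$, one for each $0\le j_3\le s_3$ with $6\mid b+2j_3$;
\item if $g=4$, one for each pair $0\le j_3\le s_3$, $0\le j_4\le s_4$ with
$8\mid b+4j_3+j_4$.
\end{itemize}
\end{itemize}
On a general surface of a component, the monodromy of the pencil is
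transitive on the Weierstra\ss\ points in case {\rm (T)}. In case {\rm (I)}
it has two orbits, of sizes $1$ and $2g+1$.

{\rm (3)} A component has dimension
$$(2g+3)b+(2g-4)(1-q)-9s_3-8s_4-27s_5-18d ,$$
and is unirational if $q=0$. Its general surface has ample canonical class.
The fundamental group is that of an orbifold curve of genus $q$ with $d$
points of order $2$.
\end{teo}

So the mechanism proposed in \cite{bcp} does separate components in the
whole sector. The theorem also shows that Horikawa's pattern of one or two
components breaks down at slope $8/3$.

\begin{cor}\label{count}
Assume $(*)$ and set $x=3K^2-8\chi+32$. If $x<0$, the regular surfaces form
one or two deformation types. If $x>0$, they form
$$\tfrac{23}{2400}\,x^2+O(x)$$
deformation types. Of these, $\frac1{300}x^2+O(x)$ consist of simply
connected surfaces with primitive canonical class, all homeomorphic to each
other. The implied constants are absolute.
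\end{cor}

For example, $\M_{115,42}$ has $34$ connected components: $9$ with $g=2$,
$22$ with $g=3$ and $3$ with $g=4$.

Neither bound in $(*)$ can be relaxed without changing the list. For
$\chi=41$, $K^2=112$ a pencil of genus $5$ occurs \cite{rm}, and for
$K^2=3\chi-10$ the canonical map can be birational. In particular we say
nothing about the space $\M_{6,5}$ of \cite{bcp}.

On the Noether line the two deformation types have recently been shown to be
diffeomorphic, and even symplectomorphic \cite{ak,aak}. This suggests the
following

\begin{question}
Are the homeomorphic surfaces of Corollary \ref{count} all diffeomorphic?
\end{question}

Our method needs no list of strata and no classification of degenerate
fibres. We prove that the deformations preserving the hyperelliptic
involution are always unobstructed. The obstructions come from the low part
of the Harder--Narasimhan filtration of a bundle of binary forms on the base
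curve. The main point is that this part is tiny: generically it is detected
by restricting a form to at most three points. Such a quotient is filled up
by the $\gl$-orbit of any form without multiple roots.

The numbers $s_m$ and $d$ are Xiao's singularity indices \cite{xp}, and the
use of Harder--Narasimhan filtrations for fibred surfaces goes back to
\cite{xs}. Obtaining the branch curve from a symmetric power of a rank $3$
bundle is modelled on the conic bundle description of genus $2$ pencils in
\cite{cpi}. The local splitting of hyperelliptic fibres was studied by
Arakawa and Ashikaga \cite{aa}, and involutions of rational double points by
Catanese \cite{cat}.

\section{Surfaces with $K^2<3\chi-10$}

Let $f:S\to C$ be a fibration of genus $g$ over a curve of genus $q$. As
usual
$$K_f^2=K_S^2-8(g-1)(q-1),\qquad \chi_f=\chi-(g-1)(q-1).$$
We write $F$ for a fibre. Under $(*)$ we have $K^2\ge78$ and
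\begin{equation}\label{Delta}
\Delta:=3\chi_f-K_f^2\ \geq\ 11+5(g-1)(q-1).
\end{equation}

\begin{lem}\label{hodge}
Let $S$ be a smooth projective surface with $K_S^2\ge78$. Then $S$ has at
most one fibration of genus $2\le g\le4$. If it has one, all $(-1)$-curves
and $(-2)$-curves lie in fibres.
\end{lem}

\begin{proof}
Otherwise put $N=F+F'$, with $F'$ a fibre of a second such fibration, or
$N=2F+\Gamma$, with $\Gamma$ a horizontal $(-1)$- or $(-2)$-curve. Then
$N^2\ge2$ and $0<K_SN\le12$, against the index theorem.
\end{proof}

\begin{prop}\label{pencil}
Let $S$ be a minimal surface of general type satisfying $(*)$, with canonical
model $X$. Then $S$ has a unique hyperelliptic fibration of genus $g\le4$.
If $\iota$ is the hyperelliptic involution, every point of the Kuranishi
base $\Def(X)$ is fixed by $\iota$.
\end{prop}

\begin{proof}
We have $K^2<3p_g-7$. By \cite[Th\'eor\`eme 5.5]{be} the canonical map then
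has degree $2$ onto a ruled surface. So $S$ has a pencil of hyperelliptic
curves.

If the pencil is irrational, then $\Delta>0$ by \eqref{Delta}, and the slope
inequality $K_f^2\ge(4-4/g)\chi_f$ of \cite{xs} gives $g\le3$. If it is
rational, we use \cite[Theorem 1]{xh} in the following form (see also
\cite[Theorem 3]{rm}): a surface with a rational hyperelliptic pencil,
$\chi\ge42$ and $K^2\le3\chi-11$ has such a pencil of genus at most $4$. Its
members have $K_SF\le6$. So $F^2=0$ by the index theorem, and there are no
base points. Uniqueness is Lemma \ref{hodge}.

Since $S/\iota$ is ruled, $\iota$ acts as $-1$ on $H^0(K_X)$. It is the only
automorphism doing so, because the canonical map has degree $2$. For
$t\in\Def(X)$ near the origin, the group $\Aut(X_t)$ is the stabilizer of
$t$ in $\Aut(X)$, and its representations on $H^0(K_{X_t})$ and $H^0(K_X)$
are isomorphic. The surface $X_t$ satisfies $(*)$, so this stabilizer
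contains an element acting as $-1$. That element is $\iota$.
\end{proof}

Now let $f:S\to C$ be any relatively minimal hyperelliptic fibration of
genus $g\ge2$, and let $X$ be its relative canonical model. Under $(*)$ this
is the canonical model, by Lemma \ref{hodge}. Put $h=g+1$. We construct a
convenient model of $S/\iota$.

Let $\hat S$ be the blow-up of $S$ at the $\epsilon$ isolated fixed points
of $\iota$. The quotient $\hat S/\iota$ is smooth and ruled over $C$. Its
branch curve is a disjoint union $B+G\sim2L$, where $G$ is the sum of the
$\epsilon$ vertical $(-2)$-curves coming from the blow-up. Let $A$ be the
relative anticanonical divisor of the ruling. The divisor $D=B-2A$ and the
divisor $2K_{S/C}$ have the same pull-back to $\hat S$. Hence $D$ is nef on
the fibres and $DF=2g-2$.

Suppose that $E$ is a vertical $(-1)$-curve with $DE=0$. Then $BE=2$, so
$GE$ is even. If $E$ met two components $G_1,G_2$ of $G$, then $2E+G_1+G_2$
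would be a fibre of $D$-degree $0$. So $E$ is disjoint from $G$ and $LE=1$.
We contract $E$, and repeat this as long as possible. Call the result
$$p:Y\to C,$$
and keep the names $A,B,G,L,D$ on $Y$.

Let $X'\to Y$ be the double cover defined by $B+G\sim2L$. Since $LE=1$ at
each step, the morphism $\hat S\to X'$ is crepant, so $X'$ has only rational
double points. The curves it contracts have degree $0$ on the pull-back of
$K_{S/C}$. Hence there is a birational morphism $X'\to X$.

In a reducible fibre $\sum\mu_\Theta\Theta$ of a ruling, adjunction gives
\begin{equation}\label{adj}
\textstyle\sum\mu_\Theta(\Theta^2+2)=2 .
\end{equation}
So the $(-1)$-curves have total multiplicity at least $2$, and one of them
has $D$-degree at most $g-1$. The image of $D$ stays nef on the fibres when
we contract it. Continuing in this way we reach a $\PP^1$-bundle $P\to C$.

Let $E_1,\dots,E_r$ be the total transforms on $Y$ of the curves contracted
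by $Y\to P$, and put $m_i=BE_i=DE_i+2$. Each $E_i$ contains a $(-1)$-curve
of $Y$, so $DE_i>0$. Comparing degrees on $F$ and on the $E_i$, we get
\begin{equation}\label{B}
B\sim hA+p^*\mathfrak b+\sum_{i=1}^r(h-m_i)E_i,\qquad 3\le m_i\le h,
\end{equation}
for a divisor $\mathfrak b$ on $C$. We put
$$b=\deg\mathfrak b,\qquad \beta=b-(g-1)r .$$

\begin{lem}\label{inv}
At most $2\epsilon$ of the $m_i$ are odd, and
$$K_f^2=2(g-1)b-\frac12\sum(m_i-2)^2,\qquad
\chi_f=\frac g2b-\frac18\sum m_i(m_i-2)-\frac\epsilon4 .$$
\end{lem}

\begin{proof}
We have $m_i\equiv GE_i \pmod 2$. A vertical class of square $-2$ has
nonzero product with exactly two of the $E_i$. This proves the first claim.
Next, $A^2=-r$, $AF=2$ and $AE_i=1$, so
$$B^2=4hb-\sum m_i^2,\qquad AB=2b-\sum m_i .$$
Substitute these in $K_f^2=\frac12D^2$ and $\chi_f=\frac12L(L-A)$.
\end{proof}

\begin{prop}\label{beta}
Assume $(*)$ and $g\le4$.
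\begin{itemize}
\item If $g=2$, then $\beta\ge5q+6$.
\item If $g=3$, then $\beta\ge20q+2$ and $b>6q+17$.
\item If $g=4$, then $q=0$, $r\le4$ and $b\ge23$.
\end{itemize}
In all cases $\beta>2gq$ and $b\ge6$.
\end{prop}

\begin{proof}
Lemma \ref{inv} gives
$$\Delta=\frac{4-g}2\,b-\frac18\sum(m_i-2)(8-m_i)-\frac34\epsilon
\ \le\ \frac{4-g}2\,b-r .$$
Indeed $m_i=3,4,5$ contribute $\frac58,1,\frac98$ respectively, and the term
$\frac34\epsilon$ supplies a further $\frac38$ for each odd $m_i$. Now use
\eqref{Delta}. For $g=4$, and for $g=3$ with $q\le1$, use also
$b\ge2\chi_f/g$.
\end{proof}

\section{On bundles associated to the branch curve}

In this section $g\ge2$ is arbitrary, $p:Y\to C$ is a $\PP^1$-bundle blown
up $r$ times, and $B$ is a divisor as in \eqref{B}. We assume that
\begin{equation}\label{hyp}
\beta>2gq .
\end{equation}
We shall often use the following fact \cite[Theorem 12.1]{li}: a line bundle
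on $Y$ which is nef on the fibres is relatively generated and has
$R^1p_*=0$.

Call a vector bundle $\mathcal E$ on $C$ {\bf positive} if its least
Harder--Narasimhan slope $\mu_{\min}(\mathcal E)$ exceeds $2q-1$. By Serre
duality we then have
$$H^1(\mathcal E)=H^1(\mathcal E(-c))=0\quad\text{for all }c\in C,$$
so $\mathcal E$ is globally generated. The same vanishing holds for a
coherent sheaf receiving a generically surjective map from $\mathcal E$. An
extension of positive bundles is positive. In characteristic zero
$\mu_{\min}$ is additive on tensor products.

Put
$$U=p_*\hol_Y(A),\qquad W=p_*\hol_Y(B).$$
The generic fibre of $p$ is a projective line over $k=\CC(C)$. The generic
fibres $U_\eta$ and $W_\eta$ are the spaces of binary forms of degrees $2$
and $2h$. For a divisor $Z$ on this line, $W_\eta(-Z)$ is the space of forms
vanishing on $Z$. Let $W^+$ be the largest positive subbundle of $W$. It
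contains the image of every map from a positive bundle to $W$.

By Riemann--Roch $\chi(\hol_Y(A))=3(1-q)-r$, so $\deg U\ge-r$. Choose a
basis $y_1,y_2,y_3$ of $U_\eta$ adapted to the Harder--Narasimhan
filtration, with corresponding slopes
$$v_1\ge v_2\ge v_3,\qquad v_1+v_2+v_3\ge-r .$$
By \eqref{B}, multiplication of forms is a generically surjective morphism
$U^{\otimes h}(\mathfrak b)\to W$. Therefore
\begin{equation}\label{mono}
y_{i_1}\cdots y_{i_h}\in W^+_\eta\quad\text{if}\quad
b+v_{i_1}+\dots+v_{i_h}>2q-1 .
\end{equation}

Contraction with $dp$ embeds $\hol_Y(A)=\Lambda^2T_Y\otimes p^*\omega_C$ in
$T_Y$ as an invertible sheaf of vertical vector fields. An invertible
subsheaf of $T_Y$ is closed under the bracket. So $U$ is a sheaf of Lie
algebras over $\hol_C$, with $U_\eta=\mathfrak{sl}_2(k)$.

Given a section $\sigma$ of $p$, put
$$U_j=p_*\hol_Y(A-j\sigma),\qquad W_j=p_*\hol_Y(B-j\sigma).$$
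The successive quotients are line bundles. Denote their degrees by
$$c_j=\deg U_j/U_{j+1}\ \ (0\le j\le2),\qquad
w_j=\deg W_j/W_{j+1}\ \ (0\le j\le2h).$$

\begin{lem}\label{cw}
\begin{itemize}
\item[(a)] We have $c_0\le\sigma^2$, with equality if $A$ is nef on the
fibres. Moreover $c_0+c_2\le c_1\le0$, and so $c_1\ge-r/2$.
\item[(b)] $w_{j_1+\dots+j_h}\ge b+c_{j_1}+\dots+c_{j_h}$.
\item[(c)] $w_{j+1}\ge w_j+c_2$ for $j<2h$.
\end{itemize}
\end{lem}

\begin{proof}
The line bundle $U_j/U_{j+1}$ is the image of $U_j$ in
$\hol_\sigma(A-j\sigma)$, which has degree $(1-j)\sigma^2$. The bracket
induces a nonzero map $(U_0/U_1)\otimes U_2\to U_1/U_2$. Together with
$c_0+c_1+c_2\ge-r$ this gives (a). Multiplication gives (b).

For (c), choose a coordinate $x$ on the generic fibre with $\sigma=\infty$.
Write $B\sim2h\sigma+V$ with $V$ vertical. Local sections of $W_j$ are then
the polynomials in $x$ of degree at most $2h-j$ whose vertical poles are
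bounded by $V$. A local section of $U_2$ is a regular vector field
$a\,\partial_x$ with $a\in k$. It kills the functions from $C$, so it is
tangent to every component of every fibre. Hence it does not increase the
order of pole along such a component. We obtain a map
$U_2\otimes W_j\to W_{j+1}$, which is nonzero on the graded pieces.
\end{proof}

\begin{lem}\label{flag}
Let $g\ge3$. Assume that $c_0\le-r/2$, and that $w_\nu\ge0$ for $\nu=0$ or
$\nu=1$. Then $W_2$ is positive.
\end{lem}

\begin{proof}
We show that $w_j>2q$ for all $j\ge2$. We have $c_1\ge-r/2$ and
$c_2\ge-r-c_0-c_1\ge-r/2$. So for $j\ge h$, Lemma \ref{cw}(b) gives
$w_j\ge b-hr/2\ge\beta$.

Let $2\le j<h$. Using $c_0+c_1\ge-r-c_2$ and $-r/2\le c_1\le0$, we find
\begin{align*}
w_j&\ge b+(h-j)(c_0+c_1)+(2j-h)c_1\\
&\ge b-\max(h-j,h/2)\,r-(h-j)c_2\ \ge\ \beta-(h-j)c_2 .
\end{align*}
On the other hand $w_j\ge(j-\nu)c_2$ by Lemma \ref{cw}(c). Eliminating $c_2$
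gives
$$w_j\ge\frac{j-\nu}{h-\nu}\,\beta\ge\frac\beta g>2q .\qedhere$$
\end{proof}

For the rest of the section $B$ is a reduced curve, and $\Phi\in W_\eta$ is
its equation. Let $Z_i$ be the divisor of $y_i$ on the generic fibre.

\begin{prop}\label{small}
Suppose that $W$ is not positive. Then $b+hv_3\le2q-1$, and the following
holds.
\begin{itemize}
\item[(a)] If $g\ge3$, there is a section $\sigma$ with $c_0=v_3$ and
$W^+_\eta\supset W_\eta(-2\sigma)$.
\item[(b)] If $g=2$, then either $W^+_\eta\supset W_\eta(-Z_1)$, or there is
a section $\sigma\subset B$ which is a zero of $y_1$ and satisfies
$W^+_\eta\supset W_\eta(-Z_1-\sigma)$.
\end{itemize}
\end{prop}

\begin{proof}
The inequality follows from \eqref{mono}.

(a) Since $b-hr/2\ge\beta>2q-1$, we get $v_3<-r/2$. Hence $v_1+v_2>v_3$. The
bracket $[y_i,y_j]$ lies in the span of the $y_l$ with $v_l\ge v_i+v_j$. If
$v_2=v_3$, then $ky_1$ would be an ideal of $\mathfrak{sl}_2$. So $v_2>v_3$,
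and $\langle y_1,y_2\rangle$ is both a subalgebra and a step of the
filtration.

A two-dimensional subalgebra of $\mathfrak{sl}_2$ consists of the vector
fields vanishing at a point. This point is a section $\sigma$ with
$c_0=v_3$. If $\nu\in\{0,1\}$ is the multiplicity of $\sigma$ in $B$, then
$\Phi$ gives a nonzero section of $W_\nu/W_{\nu+1}$. So $w_\nu\ge0$ and
Lemma \ref{flag} applies.

(b) Here all $m_i$ equal $3$. Thus $B\sim3A+p^*\mathfrak b$, and $A$ is nef
on the fibres if $D=B-2A$ is. We use this proposition only for the pairs
constructed in Section 1, and we assume this nefness.

Since $b+v_1+v_2+v_3\ge\beta$, by \eqref{mono} the space $W^+_\eta$ contains
$y_1\cdot\langle y_1,y_2\rangle\cdot U_\eta$. If $y_1,y_2$ have no common
zero, this is $W_\eta(-Z_1)$. If they have a common zero $\sigma$, it is
$W_\eta(-Z_1-\sigma)$.

It remains to show that $y_1y_3^2\in W_\eta^+$ when $\sigma\not\subset B$.
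This is clear if $v_2=v_3$. Otherwise $v_3=c_0=\sigma^2$, and so
$b+3v_3=B\sigma\ge0$. The numbers $u_i=v_i+b/3$ are then nonnegative, and
$$u_1+2u_3\ge\tfrac12(u_1+u_2+u_3)\ge\beta/2>2q .\qedhere$$
\end{proof}

The Lie algebra $\gl=\gl(k)$ acts on binary forms by the operators
$x_i\partial/\partial x_j$.

\begin{cor}\label{orbit}
For a pair $(Y,B)$ as in Section 1 which satisfies \eqref{hyp}, we have
$W^+_\eta+\gl\cdot\Phi=W_\eta$.
\end{cor}

\begin{proof}
By Proposition \ref{small} it suffices to show that $\gl\cdot\Phi$ maps onto
$\hol_Z$ in two cases: $\deg Z=2$; or $\deg Z=3$ and $Z\ge2\sigma$ for a
root $\sigma$ of $\Phi$.

The space $\gl\cdot\Phi$ is spanned by the products of linear forms with
polars of $\Phi$. As $\Phi$ has no multiple root, some polar $\Phi_0$ is
invertible on $Z$. Divide by $\Phi_0$, and take a coordinate $x$ which is
finite on $Z$. The image then contains $\langle1,x\rangle$, which settles
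the first case.

In the second case, the polar $\Phi_1$ with respect to $\sigma$ has a simple
zero at $\sigma$. So $\rho=\Phi_1/\Phi_0$ is not constant on $Z$. The image
contains $\rho$ and $\rho x$. These cannot both lie in $\langle1,x\rangle$,
because $1,x,x^2$ is a basis of $\hol_Z$.
\end{proof}

\section{The deformations of the canonical model}

Let $\mathcal D$ be the sheaf of first order differential operators on $L$.
It is an extension of $T_Y$ by $\hol_Y$, and it acts on $L^{\otimes2}$.
Applying operators to the equation of $B+G$ gives a complex in degrees $0$
and $1$,
$$\mathcal K=[\,\mathcal D\longrightarrow\hol_Y(B+G)\,].$$
The surface $X'$ is a hypersurface in the total space $\mathbb L$ of $L$.
The invariant part of the direct image of its tangent complex
$[T_{\mathbb L}|_{X'}\to N_{X'}]$ is $\mathcal K$. Thus
$$\Ext^i(\Omega^1_{X'},\hol_{X'})^\iota=\HH^i(Y,\mathcal K),$$
and similarly after twisting by a line bundle from $C$. Let
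$\mathfrak g\subset p_*\mathcal D$ be the sheaf of $\hol_C$-linear
operators. Its generic fibre is $\gl$, acting as in Section 2.

The next theorem holds in every genus.

\begin{teo}\label{van}
Let $X\to C$ be the relative canonical model of a hyperelliptic fibration of
genus $g\ge2$ with $\beta>2gq$. Then for every fibre $F$ we have
$\HH^2(\mathcal K(-F))=0$ and
$$\Ext^2(\Omega^1_X,\hol_X(-F))^\iota=\Ext^2(\Omega^1_X,\hol_X)^\iota=0 .$$
In particular $\Def(X)^\iota$ is smooth.
\end{teo}

\begin{proof}
The sheaf $\mathcal Ext^j(\Omega^1_{X'},\hol_{X'})$ has finite support for
$j=1$ and vanishes for $j\ge2$. The fibres have dimension $1$, so
$R^2p_*\mathcal K=0$. If $F$ lies over $c$, it follows that
$$\HH^2(\mathcal K(-F))=H^1(C,R^1p_*\mathcal K\otimes\hol_C(-c)).$$
The sheaf $R^1p_*\mathcal D$ is torsion. So the natural map
$W\to R^1p_*\mathcal K$ is generically surjective, and its generic kernel
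contains $\gl\cdot\Phi$. By Corollary \ref{orbit}, $W^+\to R^1p_*\mathcal K$
is still generically surjective. Hence the group above vanishes.

By Serre duality, $\Omega^1_{X'}\otimes\omega_{X'}(F)$ has no nonzero
invariant section. The sheaf $\Omega^1_X$ is torsion free, since $X$ is
normal with hypersurface singularities. The pull-back of $\omega_X$ maps to
$\omega_{X'}$, since these singularities are canonical. So sections of
$\Omega^1_X\otimes\omega_X(F)$ pull back injectively to $X'$. Therefore
neither this sheaf nor its subsheaf $\Omega^1_X\otimes\omega_X$ has a
nonzero invariant section. Now apply Serre duality on $X$.
\end{proof}

\begin{cor}\label{smooth}
Assume $(*)$. Then $\Def(X)_{\rm red}=\Def(X)^\iota$ is smooth, and every
component of $\M_{K^2,\chi}$ contains smooth canonical models.
\end{cor}

\begin{proof}
The first claim follows from Propositions \ref{pencil} and \ref{beta} and
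Theorem \ref{van}.

For the second, choose $X$ in the component with least total Tjurina number.
This number is constant on $\Def(X)_{\rm red}$. It drops at every point
other than the origin of the versal base of a rational double point. So the
family over $\Def(X)_{\rm red}$ is locally trivial, and the map
$$\Ext^1(\Omega^1_X,\hol_X)^\iota\to H^0(T^1_X)^\iota$$
is zero.

Consider the sheaf $\mathcal E=\mathcal Ext^1_f(\Omega^1_X,\hol_X)^\iota$ on
$C$. By the Leray spectral sequence, all its sections come from
$\Ext^1(\Omega^1_X,\hol_X)^\iota$, and
$$H^1(\mathcal E(-c))\subset\Ext^2(\Omega^1_X,\hol_X(-F))^\iota=0 .$$
So $\mathcal E$ is globally generated. It maps onto $(f_*T^1_X)^\iota$,
because $R^2f_*T_X=0$. We conclude that $H^0(T^1_X)^\iota=0$.

This excludes singular points which are not fixed by $\iota$. At a fixed
singular point, embed $X$ in $\CC^3$ so that $\iota$ is linear and the
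equation $\varphi$ is an eigenvector. Invariant elements of $T^1_X$ are the
classes in $\hol/(\varphi,\partial\varphi)$ of functions with the same
eigenvalue as $\varphi$. If $\varphi$ is invariant, the class of $1$ is a
nonzero such element.

If $\varphi$ is anti-invariant, its quadratic part is $uw$, with $u$
anti-invariant and $w$ invariant. A third eigencoordinate $v$ must be
anti-invariant, since otherwise $u$ divides $\varphi$. The class of $v$ is
then a nonzero invariant element. So $X$ is smooth.
\end{proof}

This proves part (1) of Theorem \ref{main}: the reduced moduli space is
locally the quotient of a smooth germ by a finite group, hence locally
irreducible.

\section{Surfaces of type (T) and (I)}

From now on we assume $(*)$ and $g\le4$.

\begin{df}
The pair $(Y,B+G)$ is {\bf standard} if $B+G$ is smooth and each singular
fibre of $p$ is a chain of one of the following kinds. Here $\Theta,\Theta'$
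are $(-1)$-curves, and the curves $G_1,G_2$ in all these fibres are the
components of $G$.
\begin{itemize}
\item Kind $m$, for $3\le m\le h$. The fibre is $\Theta+\Theta'$ if $m$ is
even and $\Theta+G_1+\Theta'$ if $m$ is odd. We have $B\Theta=m$ and
$B\Theta'=2h-m$.
\item Double, only for $g=3$. The fibre is $G_1+2\Theta+G_2$, with
$B\Theta=4$.
\end{itemize}
We write $s_m$ and $d$ for the numbers of these fibres.
\end{df}

On a standard pair $A$ is nef on the fibres. We obtain $P$ by contracting
$\Theta$, and then $G_1$ if it is present. So a fibre of kind $m$
contributes one $m_i=m$ if $m$ is even, and two if $m$ is odd. A double
fibre contributes two $m_i=4$. Also $\epsilon=s_3+s_5+2d$. Lemma \ref{inv}
now reads
\begin{equation}\label{std}
\begin{aligned}
\chi_f&=\tfrac g2b-s_3-s_4-4s_5-\tfrac52d,\\
K_f^2&=2(g-1)b-s_3-2s_4-9s_5-4d .
\end{aligned}
\end{equation}
These equations say precisely that $(g,q,s_3,s_4,s_5,d)$ is a numerical type
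and that $b$ is the integer attached to it. For $g=3$ they give
\begin{equation}\label{b3}
b=2\Delta+4s_3+2s_4+7d .
\end{equation}
The proof of Proposition \ref{beta} is numerical, so its inequalities hold
for every numerical type.

Conversely, take the double cover of a standard pair whose invariants
\eqref{std} satisfy $(*)$, and contract the $(-1)$-curves over $G$. Since
$D\Theta$ and $D\Theta'$ are positive, the canonical class is ample on the
fibres. By Lemma \ref{hodge} the surface is minimal and has no
$(-2)$-curves. So it has ample canonical class.

Suppose that the curve $B$ of a standard pair contains a section $\sigma$,
and put $e=-\sigma^2$. As $\sigma$ is disjoint from $G$, we have $d=0$. For
$m\le g$ let $j_m$ be the number of fibres of kind $m$ in which $\sigma$
meets $\Theta$. From $\sigma^2=B\sigma=2L\sigma$ and \eqref{B} we see that
$e$ is even and
\begin{equation}\label{e}
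ge=b+\sum(h-m_i)E_i\sigma=
\begin{cases}
b&(g=2),\\ b+2j_3&(g=3),\\ b+4j_3+j_4&(g=4).
\end{cases}
\end{equation}
These are the congruences in Theorem \ref{main}. In particular $e\ge b/g$,
so $e>2q$ and $e\ge r/2$. The divisors $A-\sigma$, $B-\sigma$ and
$B-2\sigma$ are nef on the fibres. Hence
$$c_0=-e,\qquad c_1=0,\qquad c_2=e-r,\qquad W_1/W_2=\hol_C .$$

\begin{lem}\label{sec}
In this situation $W_2$ is positive if $g\ge3$. For $g=2$ it is positive
provided that
\begin{equation}\label{bal}
\mu_{\min}(U_1)\ge\min\bigl(0,\tfrac12(e-r)-1\bigr).
\end{equation}
If $W_2$ is positive, then $|B-\sigma|$ is base point free.
\end{lem}

\begin{proof}
For $g\ge3$ apply Lemma \ref{flag} with $\nu=1$. For $g=2$ we have
$w_2\ge b+c_0+2c_1=b/2>2q$. The map $U_1^{\otimes3}(\mathfrak b)\to W_3$ is
generically surjective, and
$$b+3\mu_{\min}(U_1)\ge\min(b,\tfrac32\beta-3)>2q .$$
Finally, an extension of $\hol_C$ by a positive bundle is globally
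generated, and $B-\sigma$ is relatively generated.
\end{proof}

The proof uses only the class of $B$ and the triviality of
$\hol_\sigma(B-\sigma)$. We shall also apply it before knowing that a smooth
curve $B$ exists.

\begin{df}\label{TI}
A surface coming from a standard pair is
\begin{itemize}
\item of {\bf type (T)} if $B$ is irreducible and $H^1(Y,B)=0$;
\item of {\bf type (I)} if $B=\sigma+B'$ with $\sigma$ a section, $B'$
irreducible, and $H^1(Y,B-2\sigma)=0$.
\end{itemize}
Its {\bf label} consists of the letter T or I, the numerical type, and the
following data. In case (I) we record the numbers $j_m$. In case (T) with
$g=3$ and $s_4=d=0$ we record the parity of $P$, that is, of the
self-intersection of its sections.
\end{df}

In the last case no choice enters the construction of $P$. So, by
Proposition \ref{pencil}, the label depends only on the surface. We now show
that every component contains a surface of type (T) or (I).

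By Corollary \ref{smooth}, a component contains a surface with ample
canonical class. Its reduced Kuranishi family gives a smooth family of pairs
$(Y_t,B_t+G_t)$, with $Y_t=\hat S_t/\iota$ and smooth branch curve. The
complex $\mathcal K$ is then quasi-isomorphic to
$\mathcal T=T_Y(-\log(B+G))$. The tangent space to the base at $t$ is
$H^1(T_{S_t})^\iota=H^1(Y_t,\mathcal T)$.

The relative Douady space of the family $Y_t$ is a countable union of
complex manifolds. By Sard's theorem some $t$ is a regular value for all
their projections to the base. We call the corresponding surface
{\bf general}. Every effective divisor $\Gamma$ on its $Y$ extends to first
order in every direction. This means that
\begin{equation}\label{gen}
\HH^1(\mathcal K)=H^1(\mathcal T)\longrightarrow H^1(\hol_\Gamma(\Gamma))
\quad\text{is zero.}
\end{equation}

\begin{prop}
The pair of a general surface is standard.
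\end{prop}

\begin{proof}
As $K_S$ is ample, $D$ has positive degree on each component $\Theta$ of a
fibre with $\Theta\not\subset G$. Suppose that $\Theta\subset B$. Then
$\Theta^2=2L\Theta$ is even and $D\Theta=-\Theta^2-4$, so $\Theta^2\le-6$.
By \eqref{adj} the $(-1)$-curves of this fibre have total multiplicity at
least $6$. This gives $DF\ge8$, which is impossible for $g\le4$.

Now let $\Theta\not\subset B+G$ lie in the fibre $F$. The map
$H^1(\mathcal T)\to H^1(\mathcal T|_F)$ is onto by Theorem \ref{van}. The
map $H^1(\mathcal T|_F)\to H^1(\hol_\Theta(\Theta))$ is onto because the
underlying map of sheaves on the curve $F$ has cokernel of finite length. By
\eqref{gen}, $\Theta^2\ge-1$.

So a singular fibre consists of $(-1)$-curves and disjoint $(-2)$-curves
from $G$. It is connected and not negative definite. Hence it contains one
of the chains $(-1,-1)$, $(-1,-2,-1)$, $(-2,-1,-2)$, and each of these
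supports a whole fibre. Finally $B\Theta=D\Theta+2\ge3$ for each
$(-1)$-curve, and $(B+G)\Theta$ is even. For the last chain $B\Theta=h$ must
be even, so $g=3$.
\end{proof}

\begin{lem}\label{move}
Let $\Gamma$ be an effective divisor on the $Y$ of a general surface. Assume
that it cuts a reduced divisor $Z$ of degree at most $2$ on the generic
fibre. Let $\mathfrak p\subset\gl$ be the stabilizer of $Z$. If
$W^+_\eta+\mathfrak p\cdot\Phi=W_\eta$, then
$H^1(C,p_*\hol_\Gamma(\Gamma))=0$.
\end{lem}

\begin{proof}
Consider the morphism
$$\mathfrak g\longrightarrow p_*\hol_Y(B+G)\oplus p_*\hol_\Gamma(\Gamma).$$
Its second component is generically surjective, with generic kernel
$\mathfrak p$. By hypothesis, $W^+$ maps generically onto the cokernel of
the morphism. So the cokernel has no $H^1$, and the morphism is onto on
$H^1$.

Hence every class in
$H^1(p_*\hol_\Gamma(\Gamma))\subset H^1(\hol_\Gamma(\Gamma))$ comes from a
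class in $H^1(\mathcal D)$ which vanishes in $H^1(\hol_Y(B+G))$. Such a
class lifts to $\HH^1(\mathcal K)$. Now use \eqref{gen}.
\end{proof}

\begin{prop}\label{general}
A general surface is of type (T) or (I).
\end{prop}

\begin{proof}
We first note that for $g=2$ the curve $B$ contains no curve $\Gamma$ with
$\Gamma F=2$. For such a curve $\Gamma^2=B\Gamma=3A\Gamma+2b$. The Hurwitz
formula gives $\Gamma^2\ge A\Gamma$, so $A\Gamma\ge-b$. Since
$(\Gamma-A)F=0$, the index theorem yields the contradiction
$$0\ge(\Gamma-A)^2=A\Gamma+2b-r\ge\beta .$$
We note also that $B^2\ge h(4b-hr)>0$ for every $g$.

\smallskip
{\it Case 1: $B$ contains no section.} We show that $W$ is positive. Then
$H^1(Y,B)=0$, and $B$ is nef and big, hence connected. So the surface is of
type (T).

Suppose that $W$ is not positive, so that $b+hv_3\le2q-1$. We claim:
\begin{equation}\label{claim}
\text{if $W^+_\eta\supset W_\eta(-2\sigma)$ for a section $\sigma$, then }
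c_0=\sigma^2\ge q-1 .
\end{equation}
Indeed, put $\sigma=\infty$. The forms $\Phi$ and $\partial_x\Phi$ have
orders $0$ and $1$ at $\sigma$. So Lemma \ref{move} gives
$H^1(\hol_\sigma(\sigma))=0$, and Riemann--Roch proves the claim.

Since $b\ge6$, we have $b+h(q-1)>2q-1$. Therefore $c_0\ne v_3$ in
\eqref{claim}. For $g\ge3$ this contradicts Proposition \ref{small}(a).

Let $g=2$. By Proposition \ref{small}(b), $W^+_\eta\supset W_\eta(-Z_1)$ for
every adapted basis. By Proposition \ref{beta},
$$v_3<-r/3-2\le v_1-2 .$$
There are three possibilities.
\begin{itemize}
\item $v_1=v_2$. Then $W^+_\eta$ also contains $W_\eta(-Z_2)$. As
$W^+\ne W$, the forms $y_1,y_2$ have a common zero $\sigma$. Then
$W^+_\eta\supset W_\eta(-\sigma)$ and $c_0=v_3$, which we have excluded.

\item $v_1>v_2$ and $Z_1=2\sigma$. Then $c_2=v_1\ge-r/3$. We have $c_0\ge-1$
by \eqref{claim}, and $c_1\ge c_0+c_2$. So
$v_3\ge\min_jc_j\ge-r/3-1$, a contradiction.

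\item $v_1>v_2$ and $Z_1$ is reduced. Let $M\subset U$ be the line subbundle
of degree $v_1$, and let $\Gamma\in|A-p^*M|$ be the corresponding divisor.
By the opening remark and the assumption of Case 1, $\Phi$ is invertible on
$Z_1$. Over $\bar k$ write $Z_1=\{x_0x_1=0\}$. The forms
$x_0\partial_0\Phi$ and $x_1\partial_1\Phi$ span $\hol_{Z_1}$. By Lemma
\ref{move} the bundle
$$p_*\hol_\Gamma(\Gamma)=(U/M)\otimes M^{-1}$$
has no $H^1$. But it has a quotient of slope $v_3-v_1<-1$, whose Euler
characteristic is negative.
\end{itemize}

\smallskip
{\it Case 2: $B$ contains a section $\sigma$.} We show that $W_2$ is
positive. Then $H^1(Y,B-2\sigma)=0$. By Lemma \ref{sec} the curve $B-\sigma$
is nef, and its square is $B^2+e>0$. So it is connected, and the surface is
of type (I).

By Lemma \ref{sec} we may suppose that $g=2$ and that \eqref{bal} fails.
Then $U_1$, which has degree $e-r$, has a line subbundle $M$ with
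$$\deg U_1/M<0,\qquad \deg U_1/M-\deg M<-2 .$$
Let $\Gamma\in|A-\sigma-p^*M|$ be the corresponding divisor. Its horizontal
part is a section $\sigma'$. We have $\sigma'\ne\sigma$, because
$\deg U_1/U_2=0$. So $\sigma'\not\subset B$ by the opening remark.

Since $2e=b\ge r$, we have $\mu_{\min}(U)\ge\min_jc_j=-e$. Thus
$$\mu_{\min}\bigl(M\otimes U_1\otimes U(\mathfrak b)\bigr)\ge(e-r)-e+b=\beta,$$
and so $W^+_\eta\supset W_\eta(-2\sigma-\sigma')$.

Choose $x$ with $\sigma=0$ and $\sigma'=\infty$. Then
$\Phi=a_1x+\dots+a_6x^6$ with $a_1a_6\ne0$. The coefficients of $1,x,x^6$ in
$\Phi$, $x\partial_x\Phi$ and $\partial_x\Phi$ are
$$(0,a_1,a_6),\qquad(0,a_1,6a_6),\qquad(a_1,2a_2,0).$$
These vectors are independent. By Lemma \ref{move} the line bundle
$(U_1/M)\otimes M^{-1}$ has no $H^1$. This is impossible, as its degree is
less than $-2$.
\end{proof}

\section{The families}

Call a label {\bf admissible} if it occurs in the list of Theorem
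\ref{main}(2). By \eqref{std} and \eqref{e}, the label of a surface is
always admissible. Let $\mathcal F_\lambda\subset\M_{K^2,\chi}$ be the set
of surfaces with label $\lambda$.

We first determine when the square root $L$ exists. Let $Y$ have the
singular fibres prescribed by a numerical type, and define the class $B$ by
\eqref{B}. Then $B+G$ has even degree on every vertical curve. On the
pull-back of a section $\tau$ of $P$ it has degree $h\tau^2+b+d$. The
N\'eron--Severi lattice of $Y$ is unimodular, so $L$ exists if and only if
\begin{equation}\label{par}
h\tau^2+b+d\equiv0\pmod2 .
\end{equation}
For even $g$ this fixes the parity of $P$. For $g=3$ it always holds, by
\eqref{b3}. If $g=3$ and $s_4+d>0$, the other choice of contraction in a
fibre of kind $4$, or in a double fibre, changes $P$ by an elementary
transformation. In that case we may always take $P$ even.

\begin{prop}\label{exist}
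If $\lambda$ is admissible, then $\mathcal F_\lambda$ is not empty.
\end{prop}

\begin{proof}
Let $\tau_1,\tau_2,\tau_3$ be three constant sections of $C\times\PP^1$. Let
$\xi_i$ be a nonzero constant vertical vector field vanishing on the two
sections other than $\tau_i$. The $\xi_i$ form a basis of $\mathfrak{sl}_2$.

\smallskip
{\it Type (T).} Create each fibre of even kind by blowing up one point, and
each fibre of odd kind by blowing up two points of one fibre. Place these
$r'=r-2d$ points cyclically on $\tau_1,\tau_2,\tau_3$. Create each double
fibre by blowing up a point and then the node of the new fibre. Finally, if
necessary, make one elementary transformation in a smooth fibre to give $P$
the required parity.

The field $\xi_i$ becomes a section of $U$ after multiplication by a local
parameter at certain points of $C$. These are the points under the centres
on $\tau_i$, under the double fibres, and under the elementary
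transformation. Hence
$$v_3\ge-\lceil r'/3\rceil-d-1\ge-r'/3-d-5/3 .$$
It follows, using \eqref{b3} for $g=3$, that
$$b+hv_3\ \ge\ \beta-5,\quad (b-20)/3,\quad b-15$$
for $g=2,3,4$ respectively. By Proposition \ref{beta} each of these exceeds
$2q-1$. So $W$ is positive, and $|B|$ is base point free. A general member
is smooth and disjoint from $G$. It is irreducible because $B^2>0$.

\smallskip
{\it Type (I).} Define the even number $e$ by \eqref{e}. We need a ruled
surface $Y$ with the prescribed fibres and with a section $\sigma$ of square
$-e$ disjoint from $G$. For $g\ge3$ any such surface will do. One is
obtained by blowing up a $\PP^1$-bundle away from a section of square $-e$.

For $g=2$ we must also arrange \eqref{bal}. Take $\sigma=\tau_3$. Create
each singular fibre by blowing up a point of some $\tau_i$ and then the
infinitely near point on $\tau_i$. Use $\sigma$ for $\min(s_3,e/2)$ of the
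fibres, and divide the others as evenly as possible between $\tau_1$ and
$\tau_2$. If $e>r$, make $e-r$ further elementary transformations at points
of $\sigma$ in smooth fibres. For $i=1,2$, the field $\xi_i$ becomes a
section of $U_1$ after multiplication by the square of a local parameter at
each fibre assigned to $\tau_i$. This gives \eqref{bal}.

Now name the components $\Theta,\Theta'$ in accordance with the $j_m$.
Choose $L$ with the required degrees on the vertical curves and with
$\hol_\sigma(2L)\cong\hol_\sigma(\sigma)$. This is possible because $e$ is
even. Put $B=2L-G$. By \eqref{e} its invariant $b$ is the prescribed one. By
Lemma \ref{sec}, $W_2$ is positive and $|B-\sigma|$ is base point free. A
general member $B'$ is smooth and disjoint from $\sigma+G$. It is
irreducible because its square is positive.
\end{proof}

\begin{prop}\label{irr}
If $\lambda$ is admissible, then $\mathcal F_\lambda$ is the image of an
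irreducible algebraic family. It is open in the analytic topology.
\end{prop}

\begin{proof}
In case (T) we may fix the parity of $P$, as explained after \eqref{par}.
The $\PP^1$-bundles of given parity over curves of genus $q$ form an
irreducible family, since the stack of rank $2$ bundles of given degree on
such curves is irreducible. For given $P$, the centres of the blow-ups vary
in an irreducible variety. The numerical class of $L$ is fixed, so $L$
varies in a torsor under ${\rm Pic}^0(C)$. Thus the pairs $(Y,L)$ form an
irreducible family.

Over the open set where $H^1(Y,2L-G)=0$, the spaces $H^0(Y,2L-G)$ form a
vector bundle. The sections which define surfaces of type (T) are an open
subset of it.

In case (I), contract all components of fibres which do not meet $\sigma$.
We obtain a $\PP^1$-bundle with a section whose normal bundle is
$N^{\otimes2}$, where $N=L|_\sigma$ has degree $-e/2$. Since $e>2q-2$, this
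is the split bundle $\PP(\hol_C\oplus N^{\otimes2})$. So $(Y,\sigma,L)$ is
determined by $C$, by $N\in{\rm Pic}^{-e/2}(C)$, and by the centres of the
blow-ups. These data form an irreducible family.

Over the open set where $H^1(Y,B-2\sigma)=0$, the number
$h^0(B-\sigma)=\chi(B-2\sigma)+1$ is constant. We conclude as before.

By Corollary \ref{smooth}, small deformations of a surface in
$\mathcal F_\lambda$ come from deformations of $(Y,B+G,L)$. The ruling and
the $(-1)$-curves are stable under deformation, and so are the components of
the smooth curve $B+G$. No new singular fibre can appear, because $K_Y^2$ is
constant. The parity of $P$ is topological, and the vanishing conditions of
Definition \ref{TI} are open. So the label does not change.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) was proved in Section 3. Let $\lambda$ be admissible. By
Propositions \ref{exist} and \ref{irr}, the closure of $\mathcal F_\lambda$
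is a component, and $\mathcal F_\lambda$ contains a dense Zariski open
subset of it. The sets $\mathcal F_\lambda$ are disjoint, so different
labels give different components. By Proposition \ref{general} every
component arises in this way. The orbits of the monodromy on the
Weierstra\ss\ points correspond to the components of $B$. This proves (2).

We have seen that the surfaces in $\mathcal F_\lambda$ have ample canonical
class. For $q=0$ the families in Proposition \ref{irr} are dominated by
rational varieties.

Since $H^0(\mathcal T)=H^2(\mathcal T)=0$, the dimension of the component is
$$-\chi(\mathcal T)=-\chi(T_Y)+\chi(\hol_B(B))-\epsilon .$$
Here $\chi(T_Y)=6(1-q)-2r$, and
$$\chi(\hol_B(B))=(2g+3)b+(2g+2)(1-q)-\sum\binom{m_i+1}2 .$$
This gives the stated formula.

It remains to compute $\pi_1(S)$. The multiple fibres of $f$ are the $d$
double fibres. The quotient of $\pi_1(S)$ by the image of the fundamental
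group of a general fibre is the orbifold group of the base (see \cite{xp}).
So we must show that this image is trivial. We use the surfaces of
Proposition \ref{exist}.

Let $\mathcal E=W$ in case (T) and $\mathcal E=W_1$ in case (I). This bundle
is globally generated, and
$$\deg\mathcal E\ge\deg W=(2g+3)b-\sum\binom{m_i+1}2>0 .$$
So the associated map from $C$ to a Grassmannian is not constant. Hence, for
general $c\in C$, some section of $\mathcal E$ vanishes at $c$ to order
exactly one.

Let $y$ be a general point of the fibre of $p$ over $c$. By global
generation there is a curve in $|B|$, containing $\sigma$ in case (I), which
meets this fibre in $(2g+1)y$ and one other point. Adding a multiple of the
section just found, we can make the curve smooth at $y$.

Over a small disc around $c$, the corresponding double cover is smooth. It
retracts onto its central fibre, the curve $z^2=x^{2g+1}$ completed by a
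smooth point, which is homeomorphic to a sphere. For a nearby smooth branch
curve, the part of $S$ over this disc is diffeomorphic to the previous one.
It is therefore simply connected, and it contains a general fibre.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
By Theorem \ref{main}(3) the irregularity equals $q$. Let $q=0$. Genus $2$
gives one or two components. Genus $4$ gives a bounded number, and genus $3$
and $4$ give none if $x<0$.

Let $g=3$ and $x>0$. The equation $5s_3+2s_4+8d=x$ has $x^2/160+O(x)$
solutions, and this counts the components of type (T). For type (I), $s_3$
runs over the integers in $[0,x/5]$ with the parity of $x$. For each of them
$b$ is even, and there are $s_3/3+O(1)$ choices of $j_3\equiv b\pmod3$. This
gives $x^2/300+O(x)$ components. Finally
$\frac1{160}+\frac1{300}=\frac{23}{2400}$.

The simply connected surfaces are those with $d\le1$. They include all
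components of type (I), and only $O(x)$ components of type (T). All but a
bounded number of these have $s_3>0$. The curve over $\Theta$ in a fibre of
kind $3$ has canonical degree $D\Theta=1$. So $K_S$ is primitive and the
intersection form is odd. By Freedman's theorem \cite{fr}, the homeomorphism
type is then determined by $K^2$ and $\chi$.
\end{proof}

\end{document}
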